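# Tautological classes and stacks of smoothable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bae and Schmitt proved that every Chow class on the stack $\mathfrak M_{0,n}$ of prestable rational curves is tautological. This is false in positive genus. We determine, in every genus, which classes on $\mathfrak M_{g,n}$ extend over the reduced limits of smooth bicanonically polarized curves. If the limits are allowed to remember some of their nodes, these are exactly the tautological classes, boundary strata included. If not, their restrictions to $\overline{\mathcal M}_{g,n}$ form the ring generated by the $\kappa$, $\lambda$ and $\psi$-classes. The proof combines torus localization on Polishchuk's spaces of curves with a nonspecial divisor and an expansion formula on étale covers of $\mathfrak M_{g,n}$.

2020 Mathematics Subject Classification: 14H10, 14C15 (Primary), 14C17, 14H20 (Secondary)

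## 1 Introduction

### Tautological classes on the stack of prestable curves

We work over $\mathbb C$ with rational Chow groups, and we exclude $(g,n)=(1,0)$. Write $\omega_{\log}=\omega(p_1+\dots+p_n)$ for the log canonical bundle on the universal curve $\pi:\mathfrak C\to\mathfrak M_{g,n}$. The basic classes are

$$\psi_i=c_1(p_i^*\omega),\qquad \kappa_a=\pi_*\big(c_1(\omega_{\log})^{a+1}\big),\qquad \lambda_j=c_j\big((R^1\pi_*\mathcal O)^\vee\big).$$

A prestable graph $\Gamma$ has a gluing map $\xi_\Gamma:\mathfrak M_\Gamma\to\mathfrak M_{g,n}$. The tautological ring $\mathrm R^*(\mathfrak M_{g,n})$ of [BS1] is spanned by the classes $\xi_{\Gamma*}\alpha$, where $\alpha$ is a monomial in $\kappa$ and $\psi$-classes. It restricts to the usual tautological ring of $\overline{\mathcal M}_{g,n}$.

Extending a theorem of Keel [Ke], Bae and Schmitt showed that $\mathrm R^*(\mathfrak M_{0,n})=\mathrm{CH}^*(\mathfrak M_{0,n})$ [BS2, Theorem 1.2]. In positive genus there are non-tautological classes, even on $\mathcal M_{12}$ [GP, vZ]. We show that what distinguishes them is their behaviour along limits of smooth curves that are worse than nodal.

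### Limits of smooth curves

Consider tuples $(C,p_1,\dots,p_n,L)$. Here $C$ is a connected, reduced, proper curve of arithmetic genus $g$, the $p_i$ are distinct smooth points, and $L$ is a line bundle. These tuples form an algebraic stack, namely the relative Picard stack over a stack of curves as in [Sm].

**Definition 1.1.** Let $\mathfrak K_{g,n}$ be the reduced closure, in this stack, of the locus where $C$ is smooth and $L\cong\omega_{\log}^{\otimes2}$.

A *designation* on a family of reduced curves is an open and closed subset of its non-smooth locus that consists of nodes. Let $\mathfrak K^\dagger_{g,n}$ be the stack of objects of $\mathfrak K_{g,n}$ with a designation.

A designated node can be smoothed, but it cannot degenerate to a worse singularity. The non-smooth locus is finite over the base, so $\mathfrak K^\dagger_{g,n}\to\mathfrak K_{g,n}$ is representable and étale. Both stacks are irreducible. Taking $L=\omega_{\log}^{\otimes 2}$ and designating all nodes gives a morphism

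$$\iota:\mathfrak M_{g,n}\longrightarrow\mathfrak K^\dagger_{g,n}.$$

Since the new stacks are singular, we use their operational Chow rings $\mathrm{CH}^*_{\mathrm{OP}}$.

**Theorem 1.2.** The image of

$$\iota^*:\mathrm{CH}^*_{\mathrm{OP}}(\mathfrak K^\dagger_{g,n})\longrightarrow\mathrm{CH}^*(\mathfrak M_{g,n})$$

is $\mathrm R^*(\mathfrak M_{g,n})$. In particular, a class on $\overline{\mathcal M}_{g,n}$ is tautological if and only if it extends to $\mathfrak K^\dagger_{g,n}$.

Without designations the answer is a smaller ring, going back to Mumford [Mu]. Let $\mathrm{Mu}^*(\overline{\mathcal M}_{g,n})$ be the subring generated by the $\kappa$, $\lambda$ and $\psi$-classes.

**Theorem 1.3.** For $2g-2+n>0$, the image of $\mathrm{CH}^*_{\mathrm{OP}}(\mathfrak K_{g,n})\to\mathrm{CH}^*(\overline{\mathcal M}_{g,n})$ is $\mathrm{Mu}^*(\overline{\mathcal M}_{g,n})$. In particular, a class on $\mathcal M_{g,n}$ is tautological if and only if it extends to $\mathfrak K_{g,n}$.

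Both theorems hold in every codimension. They require nothing of a class on non-reduced or non-smoothable curves. Some bad singularities are necessary, however. The stack of reduced local complete intersection curves is smooth and contains $\mathfrak M_{g,n}$ as an open substack, so every Chow class extends to it.

The proof runs as follows. On a family of stable curves, we mark the zeros and poles of a rational section of $\omega_{\log}^{\otimes2}$. A torus acts by rescaling tangent vectors at the markings, and it degenerates the curves to unions of lines and cuspidal rational curves. The fixed points that occur form a single orbit under permutation of the markings. Localization then forces an operational class to be a polynomial in $\lambda$ and $\psi$-classes.

When markings collide, rational tails appear and the family changes. We show that the resulting error is built from extendable classes of smaller codimension, and we conclude by induction.

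### Relation to other work

#### Tautological rings

Faber and Pandharipande [FP] characterize the tautological rings, for all $(g,n)$ at once, as the smallest system closed under gluing and forgetful pushforwards. Theorem 1.2 is instead a criterion for one class on one moduli space. For the cases in which the whole Chow ring is known to be tautological, see Larson's survey [La].

#### Singular curves and torus actions

Contracting curves by a $\mathbb G_m$-action goes back to Pinkham [Pin], and the moduli schemes we use are Polishchuk's [Po]. Alper, Fedorchuk and Smyth [AFS] evaluated tautological divisors at singular curves with $\mathbb G_m$-action. Liou and Schwarz [LS] expressed pullbacks from the Sato Grassmannian in terms of $\lambda$ and $\psi$-classes.

In dimension zero, Hoyois, Jelisiejew, Nardin, Totaro and Yakerson [HJNTY] contracted the stack of all finite algebras onto a stack of vector bundles. In our setting the smoothable locus contracts only onto an uncontrolled subvariety of a Grassmannian, which is why we need localization. Our division by Euler classes follows Atiyah–Bott [AB] and Teleman [Te].

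### Outlook and open questions

The theorems identify the tautological classes, but they do not determine the relations among them. The relation problem, solved in genus zero in [BS2], remains open in general. The Gorenstein conjecture fails [Pix], and Pixton's relations are incomplete in cohomology [CKPPPS]. We prove nothing about the completeness of the Faber–Zagier relations.

**Question 1.** What is the full ring $\mathrm{CH}^*_{\mathrm{OP}}(\mathfrak K^\dagger_{g,n})$? Which singularities account for the kernel of $\iota^*$?

**Question 2.** For classes of a fixed codimension, is it enough to extend over singularities whose $\delta$-invariant is bounded independently of $g$ and $n$?

### Structure of the paper

Section 2 introduces extendable classes and proves the expansion and localization formulas. Section 3 applies them, first to stable curves and then to prestable curves.

### Notation

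Chow groups are those of Kresch [Kr]. For the smooth stacks of infinite type below, a Chow group of fixed codimension is computed on a sufficiently large open substack of finite type.

An operational class $c$ on $\mathfrak X$ acts on $\mathrm{CH}_*(B)$ for every morphism $B\to\mathfrak X$ with $B$ of finite type and stratified by quotient stacks. It commutes with representable proper pushforwards, flat pullbacks and refined Gysin maps; see [BS1, Appendix C]. Its pullback to a smooth stack $B$ means $c\cap[B]$.

| Symbol | Meaning |
|---|---|
| $\Theta$ | the stack $[\mathbb A^1/\mathbb G_m]$, with $t$ the class of the origin |
| $\mathbf v$ | a finite list of pairs $(g_v,n_v)$ |
| $\mathfrak M_{\mathbf v}$, $\overline{\mathcal M}_{\mathbf v}$, etc. | the corresponding products |
| $\mathrm R^*$, $\mathrm{Mu}^*$ of a product | the rings generated by pullbacks from the factors |
| $\mathfrak M^\dagger_{g,n}$ | prestable curves with a designation |

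## 2 Extendable classes

### 2.1 Framed curves

To glue limits of smooth curves, we must also glue their line bundles. A *framing* of $(C,p,L)$ is a trivialization of every fibre $L|_{p_i}$. The square of the residue frames $\omega_{\log}^{\otimes2}$.

Let $\mathfrak F_{g,n}$ be the reduced closure, in the stack of framed tuples, of the smooth curves carrying this framed bundle. There are natural maps

$$\mathfrak M_{g,n}\to\mathfrak F_{g,n}\to\mathfrak K_{g,n}.$$

**Lemma 2.1.** The following morphisms extend from stacks of prestable curves to the stacks $\mathfrak F$:

(a) the gluing maps;

(b) the maps forgetting a marking, without stabilization;

(c) for a marking $h$, the map $\beta_h:\mathfrak M_{g,n}\times\Theta\to\mathfrak M_{g,n}$ that blows up $p_h\times\{0\}$ and takes the strict transform of $p_h$.

We have $\beta_h^*\psi_h=\psi_h+t$, and $\beta_h^*\psi_i=\psi_i$ for $i\ne h$.

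*Proof.* In (a), glue the line bundles using the framings. In (b), replace $L$ by $L(-2p)$, where $p$ is the forgotten point. In (c), pull back $L$.

In each case the source is reduced, and a dense subset of it maps to prestable curves with their framed bicanonical bundle. So the morphism factors through the closure $\mathfrak F$. The formula for $\psi_h$ is the formula for the normal bundle of a strict transform. ∎

A *parameter space* is a finite product $Y$ of stacks of the form $\Theta$, $\mathfrak M_{0,1}^{\mathrm{sm}}$, $\mathfrak M_{0,2}^{\mathrm{sm}}$ or $\overline{\mathcal M}_{0,m}$. We call a class on $\mathfrak M_{\mathbf v}\times Y$ *extendable* if it is pulled back from $\mathrm{CH}^*_{\mathrm{OP}}(\mathfrak F_{\mathbf v}\times Y)$. Extendable classes form a graded subring that contains the $\psi$-classes and $\mathrm{CH}^*(Y)$.

**Lemma 2.2.** Every extendable class on $\mathfrak M_{\mathbf v}\times Y$ is a sum of products $\gamma\times y$, with $\gamma$ extendable on $\mathfrak M_{\mathbf v}$ and $y\in\mathrm{CH}^*(Y)$.

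*Proof.* For every test stack $B$ we have

$$\mathrm{CH}_*(B\times Y)=\mathrm{CH}_*(B)\otimes\mathrm{CH}^*(Y),$$

naturally in $B$. For the first three kinds of factor this follows from homotopy invariance and [BS2, §2.2]. For $\overline{\mathcal M}_{0,m}$ it follows from the Künneth decomposition of the diagonal [Ke].

Given an operational class $c$, expand $c\cap(\alpha\times[Y])$ in a homogeneous basis of $\mathrm{CH}^*(Y)$. As functions of $\alpha$, the coefficients are operational classes on $\mathfrak F_{\mathbf v}$. ∎

**Lemma 2.3.** Let $h$ be a marking of $\mathfrak M_{\mathbf v}$. Let $\eta$ be a linear combination of the other $\psi$-classes and of divisor classes on $Y$. If $\gamma\in\mathrm{CH}^*(\mathfrak M_{\mathbf v}\times Y)$ and $(\psi_h+\eta)\gamma$ is extendable, then $\gamma$ is extendable.

*Proof.* By Lemmas 2.1 and 2.2, the polynomial

$$(t+\psi_h+\eta)\,\beta_h^*\gamma\in\mathrm{CH}^*(\mathfrak M_{\mathbf v}\times Y)[t]$$

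has extendable coefficients. Its first factor is monic with extendable coefficients. Descending induction on the power of $t$ shows that $\beta_h^*\gamma$ has extendable coefficients. Its constant term is $\gamma$. ∎

### 2.2 Expansion along designated nodes

We need an expansion formula on two smooth stacks $\mathfrak N$. Each has strata $[Y_\Gamma/\mathrm{Aut}\,\Gamma]$, together with

- a smooth stack $\overline Y_\Gamma$ containing $Y_\Gamma$ as an open substack,
- a finite map $\xi_\Gamma:\overline Y_\Gamma\to\mathfrak N$,
- a retraction $r_\Gamma:\overline Y_\Gamma\to Y_\Gamma$.

**(A) All designations.** Let $\mathfrak N=\mathfrak M^\dagger_{g,n}$. Cutting a curve at its designated nodes gives a prestable graph $\Gamma$. Set

$$Y_\Gamma=\mathfrak M_\Gamma,\qquad \overline Y_\Gamma=\prod_v\mathfrak M^\dagger_{g(v),n(v)}.$$

The inclusion of $Y_\Gamma$ designates no nodes, and $r_\Gamma$ forgets the designation. The map $\xi_\Gamma$ glues and designates the new nodes. We order the strata by the number of edges.

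**(B) Designated tails.** Assume $2g-2+n>0$, and add auxiliary markings $x_1,\dots,x_d$. Let $\mathfrak N\subset\mathfrak M^\dagger_{g,n+d}$ be the locus where every designated node cuts off a stable rational tree that carries only auxiliary markings and has all its nodes designated. This condition is constructible and stable under generization, so it is open.

The index $\Gamma$ is now the collection $S_1,\dots,S_m$ of sets of markings on the maximal such trees. It has no automorphisms. Set

$$Y_\Gamma=\mathfrak M_{g,n'}\times\prod_i\overline{\mathcal M}_{0,S_i\cup\{\bullet\}},\qquad n'=n+d-\sum_i(|S_i|-1).$$

Let $\overline Y_\Gamma\subset\mathfrak N$ be the smooth closed substack where each $S_i$ is cut off by a designated node. The retraction forgets the designation of the nodes that neither lie on these $m$ trees nor attach them. We order the strata by $\sum(|S_i|-1)$. We also allow products of stacks of type (B), with the product stratification.

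In both cases, initial unions of strata are open, and $\overline Y_\Gamma\setminus Y_\Gamma$ maps to later strata. The Euler class $e_\Gamma$ of the normal bundle of $Y_\Gamma$ is a product of factors $-(\psi_h+\eta)$ as in Lemma 2.3.

**Proposition 2.4.** Suppose that $\alpha\in\mathrm{CH}^e(\mathfrak N)$ has extendable pullback to every $Y_\Gamma$. Then

$$\alpha=\sum_\Gamma\xi_{\Gamma*}r_\Gamma^*\gamma_\Gamma,$$

where $\gamma_\Gamma$ is extendable of codimension $e-\operatorname{codim}Y_\Gamma$. If $\alpha$ vanishes on the open stratum, the term for that stratum is zero.

*Proof.* We first check that, for extendable $\gamma$, the class $\xi_{\Gamma*}r_\Gamma^*\gamma$ has extendable pullback to every $Y_{\Gamma'}$. We use the excess intersection formula.

In (A), the fibre product $\overline Y_\Gamma\times_{\mathfrak N}Y_{\Gamma'}$ consists of one copy of $Y_{\Gamma'}$ for each contraction $\Gamma'\to\Gamma$. Each copy contributes the pullback of $e_\Gamma\gamma$ under a gluing map. This is extendable by Lemma 2.1.

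In (B), the fibre product is empty unless each $S_i$ lies in some $S'_j$. It is then obtained from $Y_{\Gamma'}$ by replacing the tail factors with closed boundary strata. Its map to $Y_\Gamma$ glues some rational pieces to the first factor, and the excess class is a polynomial in $\psi$-classes. So we obtain an extendable class on the fibre product. By Lemma 2.2 it remains extendable after pushforward along the tail factors.

Now go through the strata in order. Suppose that $\alpha$ vanishes on the union of the strata before $\Gamma$. By excision, on the next open union it equals $\xi_{\Gamma*}\gamma$ for some $\mathrm{Aut}\,\Gamma$-invariant class $\gamma$ on $Y_\Gamma$. Its pullback to $Y_\Gamma$ is

$$|\mathrm{Aut}\,\Gamma|\,e_\Gamma\,\gamma.$$

Repeated use of Lemma 2.3 shows that $\gamma$ is extendable. Subtract $\xi_{\Gamma*}r_\Gamma^*\gamma$ from $\alpha$. By the first part of the proof, this preserves the hypothesis. The process ends because only finitely many strata have codimension at most $e$. ∎

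### 2.3 Localization

Fix a partition $\{1,\dots,d\}=J_+\sqcup J_-$ with $|J_+|\ge\max(g,2)$, and put $\epsilon_j=\pm1$ for $j\in J_\pm$.

Let $\widetilde U$ parametrize connected reduced projective curves of genus $g$ with distinct smooth points $p_1,\dots,p_n,x_1,\dots,x_d$ and a nonzero tangent vector at each of them. We require the line bundle $\mathcal O(\sum p_i+\sum x_j)$ to be ample with vanishing $H^1$. The torus $T=\mathbb G_m^{n+d}$ rescales the tangent vectors. Principal parts give a surjection $\mathbb C^{n+d}\to H^1(C,\mathcal O)$, and hence a map to the Grassmannian $\mathrm{Gr}$ of $g$-dimensional quotients.

**Theorem 2.5** (Polishchuk [Po, Theorem A])**.** The stack $\widetilde U$ is a scheme, and the $T$-equivariant map $\widetilde U\to\mathrm{Gr}$ is affine of finite type. The diagonal $\mathbb G_m$ acts with nonnegative weights on the relative coordinate algebra. Its fixed locus is a section over $\mathrm{Gr}$.

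Let $U\subset\widetilde U$ be the open subset where $H^1(C,\mathcal O(\sum_{j\in J_+}x_j))=0$. Consider the points of $U$ for which $C$ is smooth and $\omega(\sum p_i)^{\otimes2}$ has a rational section with divisor $\sum\epsilon_jx_j$ and with value $1$ in every framing. Let $Z\subset U$ be the reduced closure of this set. It is invariant under $T$ and under permutations of $J_+$.

The bundle $\mathcal O(\sum\epsilon_jx_j)$, framed by the section $1$, defines a morphism

$$\zeta:[Z/T]\longrightarrow\mathfrak F_{g,n}.$$

It is invariant under permutations of $J_+$.

**Proposition 2.6.** For each $c\in\mathrm{CH}^*_{\mathrm{OP}}(\mathfrak F_{g,n})$ there is a polynomial $P$ in the $\lambda$-classes and the $n+d$ classes $\psi$ such that

$$\zeta^*c\cap[V]=P\cap[V]$$

for every variety $V\to[Z/T]$. The same holds for products of such maps $\zeta$.

*Proof.* We may assume that $Z$ is nonempty. By Theorem 2.5, the diagonal action extends to an action of $\mathbb A^1$ that retracts $Z$ into $\mathrm{Gr}\cap U$. Scaling the coordinates outside $J_+$ to zero retracts it further into the Grassmannian $\mathrm{Gr}_+$ of quotients of $\mathbb C^{J_+}$. Both homotopies are $T$-equivariant. They preserve $Z$ because $Z$ is closed in $U$ and $T$-invariant. By homotopy invariance of $\mathrm{CH}_*(V)$, we may replace $Z$ with the projective scheme $Z_0=Z\cap\mathrm{Gr}_+$.

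The $T$-fixed points of $\mathrm{Gr}_+$ are the coordinate quotients $z_S$, for $S\subset J_+$ with $|S|=g$. The scheme $Z_0$ contains one of them, and so by symmetry it contains all. The restriction of $\zeta^*c$ to $[z_S/T]$ is a polynomial $P_S$ in the $\psi$-classes, and

$$P_{\sigma S}=\sigma P_S$$

for every permutation $\sigma$ of $J_+$.

In particular, $P_S$ is symmetric in the variables indexed by $S$, and also in those indexed by $J_+\setminus S$. It is therefore a polynomial in

- the elementary symmetric functions of $(\psi_{x_j})_{j\in S}$,
- the power sums of $(\psi_{x_j})_{j\in J_+}$,
- the remaining $\psi$-classes.

At $z_S$, the space $H^1(C,\mathcal O)$ is the sum of the tangent lines indexed by $S$. So the functions in the first item are the restrictions of $\lambda_1,\dots,\lambda_g$. We obtain a polynomial $P$, symmetric in $J_+$, that agrees with $\zeta^*c$ at $z_S$. By symmetry it agrees with $\zeta^*c$ at every fixed point.

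Let $Z'\to Z_0$ be a projective equivariant resolution of the irreducible components. The class $(\zeta^*c-P)\cap[Z']$ vanishes on the fixed locus of $Z'$, since that locus maps to the points $z_S$. For a smooth projective $T$-variety, restriction of equivariant Chow groups to the fixed locus is injective [Br, §3.2]. Hence this class is zero.

Finally, any $V\to[Z_0/T]$ has a smooth, proper, generically finite cover that lifts to $[Z'/T]$. Pull the vanishing back to this cover and push it forward to $V$.

For a product of maps $\zeta$, use the product torus and the product of the symmetric groups. The fixed points again form a single orbit, and the proof is unchanged. ∎

## 3 Comparison with the tautological ring

### 3.1 Stable curves

**Theorem 3.1.** Suppose that all pairs in $\mathbf v$ are stable. Then every extendable class on $\mathfrak M_{\mathbf v}$ restricts to an element of $\mathrm{Mu}^*(\overline{\mathcal M}_{\mathbf v})$.

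*Proof.* We use induction on the codimension $e$, for all $\mathbf v$ at once. The case $e=0$ is clear.

Let $c\in\mathrm{CH}^e_{\mathrm{OP}}(\mathfrak F_{\mathbf v})$, and let $\bar c$ be its pullback to $\overline{\mathcal M}=\overline{\mathcal M}_{\mathbf v}$. Put $N=\dim\overline{\mathcal M}$. We describe the constructions for one factor $(g,n)$. For several factors, carry them out in each factor with this same $N$ and take products.

*Step 1: a ring on the configuration space.* Let $\mathcal C\to\overline{\mathcal M}$ be the universal curve. Let $\Sigma\subset\mathcal C$ be the union of the nodes and markings, and set $\mathcal C^\circ=\mathcal C\setminus\Sigma$.

Let $X\subset\overline{\mathcal M}_{g,n+d}$ be the preimage of the fibre power $(\mathcal C^\circ)^d$. The map

$$q=(y_1,\dots,y_d):X\to(\mathcal C^\circ)^d$$

is the relative Fulton–MacPherson space [FM]. For a set $S$ of at least two auxiliary markings, let $D_S\subset X$ be the corresponding rational tail divisor. Put $\omega_j=y_j^*c_1(\omega_{\log})$. We use two rings:

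- $\mathcal R\subset\mathrm{CH}^*(X)$, generated by $\mathrm{Mu}^*(\overline{\mathcal M})$, the $\omega_j$ and the $D_S$;
- $\mathcal R'\subset\mathrm{CH}^*((\mathcal C^\circ)^d)$, generated by $\mathrm{Mu}^*(\overline{\mathcal M})$, the $\omega_j$ and the diagonals $\Delta_{ij}$.

On $X$ we have $\psi_{x_j}=\omega_j+\sum_{S\ni j}D_S$. Adding a marking $x$ changes $\kappa_a$ by $\psi_x^a$. So $\mathcal R$ contains the $\kappa$, $\lambda$ and $\psi$-classes of every moduli space obtained by forgetting auxiliary markings.

We also have $q_*\mathcal R\subset\mathcal R'$. Indeed, a monomial containing $D_S$ is pushed forward from the product of $\overline{\mathcal M}_{0,S\cup\{\bullet\}}$ with a configuration space of fewer points. Integrate over the first factor and use induction on $d$.

*Step 2: comparing two families.* Let $\mathfrak N$ be the stack in (B). Designating the nodes that lie on or attach the auxiliary tails makes $X$ an open substack of $\mathfrak N$. The universal curve over $\mathfrak N$ has contractions

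$$\widetilde C\longrightarrow C^\flat\xrightarrow{\ \rho\ }C.$$

The composite contracts all designated tails. The first map contracts only those components of the tails that carry no marking.

Explicitly, $C^\flat$ is the relative Proj over $C$ of the section algebra of $\mathcal O(\sum x_j)$. This bundle has nonnegative degree on every component of the contracted trees. It is therefore relatively generated, and its powers have no higher direct images. Thus $C^\flat$ is a flat family of reduced curves of genus $g$, and its formation commutes with base change. It has the same $\lambda$ and $\psi$-classes as $\widetilde C$.

The sections $y_j=\rho(x_j)$ lie in the smooth locus of $C$ and avoid the $p_i$. Put $L=\omega_C(\sum p_i)^{\otimes2}$. Define $f_0,f_1:\mathfrak N\to\mathfrak F_{g,n}$ by

$$f_0=(C,p,L),\qquad f_1=\Big(C^\flat,\ p,\ \rho^*\big(L(-\textstyle\sum\epsilon_jy_j)\big)\otimes\mathcal O(\sum\epsilon_jx_j)\Big),$$

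with the induced framings. The two maps agree on the dense open stratum, so $f_1$ does land in $\mathfrak F_{g,n}$.

On each $Y_\Gamma$, both maps extend to $\mathfrak F_{g,n'}\times\prod\overline{\mathcal M}_{0,S_i\cup\{\bullet\}}$. To see this, obtain $(C,p,L)$ from Lemma 2.1(b), attach the trees, and use the same formulas.

Proposition 2.4 therefore applies to $f_1^*c-f_0^*c$. The open stratum contributes nothing, so every $\gamma_\Gamma$ has codimension less than $e$. By Lemma 2.2 and the induction hypothesis, its restriction to stable curves lies in

$$\mathrm{Mu}^*(\overline{\mathcal M}_{g,n'})\otimes\mathrm{CH}^*\Big(\prod_i\overline{\mathcal M}_{0,S_i\cup\{\bullet\}}\Big).$$

On $X\cap\overline Y_\Gamma=\bigcap D_{S_i}$, every such class is restricted from $\mathcal R$. For the first factor this is Step 1, and the second factor is generated by boundary divisors [Ke]. The projection formula now gives

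$$(f_1^*c)|_X-\bar c|_X\in\mathcal R. \tag{1}$$

*Step 3: choosing the auxiliary markings.* Take a vector bundle over $\overline{\mathcal M}$ that is a quasi-projective scheme outside a closed subset of codimension greater than $N$. Apply Jouanolou's construction to this scheme. We obtain a smooth affine variety $B_0\to\overline{\mathcal M}$ for which pullback of Chow groups is injective.

The squared residue trivializes $\omega_{\log}^{\otimes 2}|_\Sigma$. For large even $k$, Serre vanishing lifts the section $1$ on $\Sigma$ to a section $s_k$ of $\omega_{\log}^{\otimes k}$ on $\mathcal C_{B_0}$.

For large $k$ there is also a finite-dimensional space $V_k$ of sections vanishing on $\Sigma$ with the following property. It surjects onto $H^0(Q,\omega_{\log}^{\otimes k})$ for every subscheme $Q$ of a fibre that avoids $\Sigma$ and has length at most $2N+2$. To construct it, multiply generators of a fixed twist of the ideal of $\Sigma$ by sections that separate all subschemes of this length.

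Over $B_0\times V_{k+2}\times V_k$ we have universal sections $s\in s_{k+2}+V_{k+2}$ and $s'\in s_k+V_k$. Their zeros avoid $\Sigma$. Remove the closed locus where one of them vanishes on a component of a fibre; it has codimension greater than $N$. Their zero divisors $D_+$ and $D_-$ are then finite and flat, of degrees $d_+$ and $d_-$. Set $d=d_++d_-$ and $|J_\pm|=d_\pm$.

Define the *defect* of a fibre to be $d$ minus the number of distinct points of $D_++D_-$. If the defect is at least $r$, then $D_++D_-$ contains a divisor of degree $j+r$ supported at $j\le r$ points. For $r\le N+1$ this imposes $j+r$ independent conditions, and the points contribute $j$ parameters. So the locus of defect at least $r$ has codimension at least $r$.

Remove the locus of defect greater than $N$, and call the result $b:B\to\overline{\mathcal M}$. The map $b^*$ is still injective.

Let $B'\to B$ parametrize orderings $D_\pm=\sum_{j\in J_\pm}y_j$. It is finite and flat of degree $d_+!\,d_-!$, and it is built by adjoining one point at a time. At each stage we pass to a residual divisor in the pullback of $\mathcal C$. This divisor has class

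$$k'\omega_j-\sum_i\Delta_{ij},$$

where $k'\in\{k,k+2\}$ and $i$ runs over the earlier indices of the same sign.

Along $\mathcal C$, a power of $\omega_j$ pushes forward to a $\kappa$-class. A monomial containing some $\Delta_{ij}$ is evaluated by restricting to that section. Consequently,

$$\mathcal R'\cap[B']\ \text{ pushes forward into }\ b^*\mathrm{Mu}^*(\overline{\mathcal M}). \tag{2}$$

Let $\widetilde B$ be the closure of the locus of defect zero in $B'\times_{(\mathcal C^\circ)^d}X$. A point of multiplicity $\mu\ge2$ contributes a factor $\overline{\mathcal M}_{0,\mu+1}$ to the fibre of $q$. So a fibre over defect $r>0$ has dimension at most $r-1$. The part of the fibre product with positive defect therefore has dimension less than $\dim B$, and

$$[\widetilde B]=q^![B'].$$

It follows that $\alpha\cap[\widetilde B]$ pushes forward to $q_*\alpha\cap[B']$ for every $\alpha\in\mathrm{CH}^*(X)$. By Step 1 and (2),

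$$\mathcal R\cap[\widetilde B]\ \text{ pushes forward into }\ b^*\mathrm{Mu}^*(\overline{\mathcal M}). \tag{3}$$

*Step 4: applying localization.* In any fibre over $\widetilde B$, at most $2N$ auxiliary markings lie on tails. Each component of $C$ therefore keeps at least $k+2-2N$ markings from $J_+$. For large $k$ this gives

$$H^1\Big(C^\flat,\mathcal O\big(\textstyle\sum_{j\in J_+}x_j\big)\Big)=0.$$

Every component of $C^\flat$ carries a marking. So $(C^\flat,p,x)$ defines a map $\widetilde B\to[U/T]$.

The section $s/s'$ trivializes $L(-\sum\epsilon_jy_j)$ and has value $1$ at every $p_i$. Smooth curves are dense in $\widetilde B$. Hence the map factors through $[Z/T]$, and its composite with $\zeta$ is $f_1$.

Proposition 2.6 gives $f_1^*c\cap[\widetilde B]=P\cap[\widetilde B]$, and $P\in\mathcal R$ by Step 1. By (1), the class $\bar c\cap[\widetilde B]$ then lies in $\mathcal R\cap[\widetilde B]$. Pushing forward and using (3), we get

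$$d_+!\,d_-!\;b^*\bar c\in b^*\mathrm{Mu}^*(\overline{\mathcal M}).$$

Since $b^*$ is injective, this completes the induction. ∎

*Proof of Theorem 1.3.* The map $\overline{\mathcal M}_{g,n}\to\mathfrak K_{g,n}$ factors through $\mathfrak F_{g,n}$, so Theorem 3.1 gives one inclusion.

For the other, the cotangent lines at the markings and $R^1\pi_*\mathcal O$ are vector bundles on $\mathfrak K_{g,n}$. Their Chern classes extend $\psi_i$ and $\lambda_j$. The universal curve is flat and proper, so

$$\alpha\longmapsto 2^{-a-1}\,\pi_*\big(c_1(L)^{a+1}\cap\pi^*\alpha\big) \tag{4}$$

is an operational class. It extends $\kappa_a$. ∎

### 3.2 Prestable curves

**Proposition 3.2.** Suppose that $\mathbf v$ contains neither $(0,0)$ nor $(1,0)$. Then every extendable class on $\mathfrak M_{\mathbf v}$ lies in $\mathrm R^*(\mathfrak M_{\mathbf v})$.

*Proof.* Given a curve, contract every edge of its dual graph whose endpoints are both stable, and call the result $\Gamma$. The curves with a given $\Gamma$ form a stratum $[W_\Gamma/\mathrm{Aut}\,\Gamma]$, where

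$$W_\Gamma=\overline{\mathcal M}_{\mathbf w}\times\prod_{v\text{ unstable}}\mathfrak M^{\mathrm{sm}}_{0,n(v)}\ \subset\ \mathfrak M_\Gamma$$

and $\mathbf w$ lists the stable vertices.

Put $\nu=\sum_{v\text{ unstable}}(3-n(v))$. This number cannot decrease under specialization. It strictly increases if an unstable component degenerates, or if a stable piece acquires an unstable component. So, when the strata are ordered by $\nu$, initial unions are open and $\mathfrak M_\Gamma\setminus W_\Gamma$ maps to later strata. There are finitely many strata for each $\nu$, and their codimension tends to infinity with $\nu$.

By [BS2, §§2.1–2.2], $\mathrm{CH}^*(W_\Gamma)$ is a polynomial ring over $\mathrm{CH}^*(\overline{\mathcal M}_{\mathbf w})$, with one variable $u_v$ for each unstable vertex. The $\psi$-classes at that vertex are $\pm u_v$. Let

$$A_\Gamma=\mathrm R^*(\overline{\mathcal M}_{\mathbf w})[u_v].$$

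Extendable classes pull back into $A_\Gamma$, by Lemmas 2.1 and 2.2 and Theorem 3.1. Tautological classes do so as well, by the pullback formula for decorated strata [BS1].

Let $\alpha$ be a class whose pullback to every $W_\Gamma$ lies in $A_\Gamma$, and suppose that $\alpha$ vanishes on the union of the strata before $\Gamma$. On the next open union it equals $\xi_{\Gamma*}\gamma$ for an invariant class $\gamma$. Then $e_\Gamma\gamma\in A_\Gamma$, where $e_\Gamma$ is the Euler class of the normal bundle.

Every edge of $\Gamma$ has an unstable endpoint, and no unstable vertex carries a loop. So each linear factor of $e_\Gamma$ is, up to sign, monic in some $u_v$. Polynomial division gives $\gamma\in A_\Gamma$.

Extend $\gamma$ to a tautological class on $\mathfrak M_\Gamma$ and subtract its pushforward from $\alpha$. After finitely many such steps nothing remains, so $\alpha$ is tautological. ∎

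### 3.3 Proof of Theorem 1.2

Let $c\in\mathrm{CH}^*_{\mathrm{OP}}(\mathfrak K^\dagger_{g,n})$. If $(g,n)=(0,0)$, then $\iota^*c$ is tautological by [BS2, Theorem 1.2]. Otherwise, pull $c$ back to $\mathfrak M^\dagger_{g,n}$.

For each stratum in (A), the map $\mathfrak M_\Gamma\to\mathfrak K^\dagger_{g,n}$ extends to $\mathfrak F_\Gamma$: glue, and designate exactly the new nodes. So Proposition 2.4 applies. Restrict its formula to the open substack $\mathfrak M_{g,n}\subset\mathfrak M^\dagger_{g,n}$ on which all nodes are designated. This gives

$$\iota^*c=\sum_\Gamma\xi_{\Gamma*}\gamma_\Gamma,$$

with $\gamma_\Gamma$ extendable on $\mathfrak M_\Gamma$. Each $\gamma_\Gamma$ is tautological by Proposition 3.2, and hence so is $\iota^*c$.

Conversely, we must extend every decorated stratum class. Let $\mathfrak S_\Gamma$ parametrize objects of $\mathfrak K^\dagger_{g,n}$ together with

- a choice of some of the designated nodes, and
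- an identification with $\Gamma$ of the graph obtained by cutting at the chosen nodes.

A designated node specializes to a designated node. So $\xi:\mathfrak S_\Gamma\to\mathfrak K^\dagger_{g,n}$ is representable, finite and unramified. Étale locally it is cut out by the smoothing parameters of the chosen nodes. Its normal cone therefore embeds canonically in the vector bundle

$$\bigoplus_{(h,h')\in E(\Gamma)}T_h\otimes T_{h'},$$

where $T_h$ is the tangent line of the branch $h$. This embedding defines a virtual pullback $\xi^!$, compatible with the operations in the definition of operational classes [Ma].

On $\mathfrak S_\Gamma$, every half-edge has a $\psi$-class. Every vertex gives a flat proper family of curves carrying the pullback of $L$, and hence $\kappa$-classes by (4). For a monomial $\alpha$ in these classes, the rule

$$z\longmapsto\xi_*\big(\alpha\cap\xi^!z\big)$$

is an operational class on $\mathfrak K^\dagger_{g,n}$. The base change of $\xi$ along $\iota$ is the gluing map $\xi_\Gamma$, with its usual normal bundle. So this class pulls back to $\xi_{\Gamma*}\alpha$. ∎
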